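\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exs}[equation]{Examples}
\newcommand{\g}{\mathfrak g}
\newcommand{\ot}{\otimes}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\Oi}{\mathcal O_{\rm int}}
\newcommand{\kk}{\Bbbk}
\newcommand{\M}{\mathsf M}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Crys}{\operatorname{Crys}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}\ }

\begin{document}

\title[Crystals and their melting]{Crystals and quantum groups are the only monoidal categories with Kac--Moody tensor product rules}
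\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the semisimple monoidal categories whose tensor product rules are those of the integrable highest weight modules of a symmetrizable Kac--Moody algebra. No duality, braiding or unitarity is assumed. Up to twisting by a scalar $3$-cocycle, such a category is either the linearization of Kashiwara's category of crystals or the module category of a multiparameter quantum group. The vanishing of a single scalar decides between the two cases.
\end{abstract}
\maketitle

\section{Introduction}

The integrable highest weight modules of a symmetrizable Kac--Moody algebra $\g$, their $q$-analogues, and their crystals at $q=0$ all obey the same rule
\begin{equation}\label{eq:rule}
X_\lambda\ot X_\mu\cong\bigoplus_\nu X_\nu^{\oplus N_{\lambda\mu}^\nu}.
\end{equation}
What distinguishes them is the associativity constraint, which is a matrix of $6j$-symbols for generic $q$ and a permutation matrix at $q=0$. In their work on level 1 perfect crystals, Benkart, Frenkel, Kang and Lee \cite{BFKL} found crystal versions of the simple Lie algebras, the exceptional Jordan algebra and the octonions. They proposed to ``melt the crystals'', that is, to pass back from these structures to quantum ones. Behind this proposal lies a basic question: which associativity constraints are compatible with \eqref{eq:rule} at all?

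For $\g=\mathfrak{sl}_n$ and categories with duals, Kazhdan and Wenzl \cite{KW} showed that the answer consists of the quantum groups and their twists. Under the further assumption of a braiding, Tuba and Wenzl \cite{TW} treated the orthogonal and symplectic groups, and Martirosyan and Wenzl \cite{MW} treated type $\mathrm G_2$. The need for other types is pointed out in \cite{NY}. These results say nothing about crystals, which form a monoidal category with neither duals nor a braiding \cite{HeK,EP}; in type A its place among the associativity constraints was studied by Davydov \cite{Da}. Nor do they apply to affine algebras, whose highest weight modules have no duals in $\Oi$.

In this paper we answer the question for every indecomposable symmetrizable $\g$, assuming only \eqref{eq:rule}. To each vertex $i$ of the Dynkin diagram we attach a scalar $z_i$, read off from the third tensor power of the $i$th fundamental object. For the quantum group it equals
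\begin{equation}\label{eq:zq}
z_i=(q_i+q_i^{-1})^{-2}.
\end{equation}
Our main result, Theorem \ref{thm:main}, is a dichotomy. If one $z_i$ vanishes, then all do, the multiplicity spaces split canonically into lines indexed by Kashiwara's crystals, and the associativity constraint permutes these lines by the crystal rule. Otherwise the category consists of the integrable highest weight modules of a multiparameter quantum group, up to a twist. Thus the crystals are forced by the tensor product multiplicities, and the only structure into which they can melt is a quantum group.

Both cases are extracted from the direct limit
\begin{equation}\label{eq:limit}
\M(V)_\mu=\varinjlim_\kappa\ \Hom(X_{\kappa+\mu},X_\kappa\ot V).
\end{equation}
Adding a tensor factor on the left produces operators on $\M(V)$. They turn out to be Kashiwara operators in the first case and Chevalley generators in the second. The limit, and the use of the two highest summands of a tensor product, go back to Kazhdan and Lusztig \cite{KL} (see also \cite{NT}), who worked with a given braided category. Composition in these spaces is the fusion operator of \cite{EV}. Our induction in the crystal case is inspired by Kashiwara's grand loop \cite{Kas} and by Joseph's uniqueness theorem for closed families of crystals \cite{J}. The rank one recursion in Section \ref{sec:melt} is a form of Wenzl's \cite{W}.

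The twists of the crystal category are classified by an explicitly defined third cohomology group, which we do not compute. It would be interesting to do so, and to find an analogue of the dichotomy for finite-dimensional modules of quantum affine algebras and their perfect crystals.

Section \ref{sec:basics} introduces the two families of categories. Section \ref{sec:main} states the theorem and sets up the operators used in its proof. In Section \ref{sec:together} we show that the $z_i$ vanish simultaneously. Sections \ref{sec:frozen} and \ref{sec:melt} treat the two cases, and the last section returns to crystal algebras.

\section{Basics on Crystals and Monoidal Categories}\label{sec:basics}

We work over an algebraically closed field $\kk$ of characteristic $0$. Let $(a_{ij})_{i,j\in I}$ be an indecomposable symmetrizable generalized Cartan matrix, with Kac--Moody algebra $\g$. Fix a weight lattice $P$ of finite rank, with coroots $h_i$, linearly independent simple roots $\alpha_i$ and fundamental weights $\Lambda_i$, so that $\alpha_j(h_i)=a_{ij}$. Let $Q$ be the root lattice, $P^+$ the set of dominant weights, and $\rho=\sum\Lambda_i$. We write $\lambda_i=\lambda(h_i)$. A dominant weight is \emph{$i$-neutral} if $\lambda_i=0$, \emph{$i$-positive} if $\lambda_i>0$, and \emph{large} if all $\lambda_i$ are large.

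Let $\B(\lambda)$ be the crystal of the irreducible module $L_\g(\lambda)$, with highest element $u_\lambda$ (see \cite{Kas,HK}). The operator $\tilde f_i$ acts on the first factor of $c\ot c'$ if $\varphi_i(c)>\varepsilon_i(c')$, and on the second otherwise. The summands of $L_\g(\kappa)\ot L_\g(\lambda)$ correspond to the maximal vectors of $\B(\kappa)\ot\B(\lambda)$. These are the $u_\kappa\ot c$ with $\varepsilon(c)\le\kappa$, meaning $\varepsilon_i(c)\le\kappa_i$ for all $i$.

\begin{defn}
A \emph{category of type $\g$} is a $\kk$-linear monoidal category $\C$ with the following properties. As a linear category it is equivalent to the semisimple category $\Oi$ of $\g$, with simple objects $X_\lambda$ ($\lambda\in P^+$). The unit is $X_0$, the tensor product preserves direct sums, and $X_\lambda\ot X_\mu$ has the same multiplicities as $L_\g(\lambda)\ot L_\g(\mu)$.
\end{defn}

We suppress associativity constraints from formulas, and all equivalences preserve the labels $\lambda$. Put
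\[
S(\lambda,\dots,\mu)_\beta=\Hom(X_{\lambda+\dots+\mu-\beta},X_\lambda\ot\dots\ot X_\mu).
\]
We call $\beta$ the \emph{level} of such a morphism, or of a morphism in the opposite direction, and we call the summand of level $0$ the \emph{Cartan part}. The space $S(\lambda,\mu)_{n\alpha_i}$ is a line if $0\le n\le\min(\lambda_i,\mu_i)$ and is zero otherwise. If $\psi$ is a $3$-cocycle on $P/Q$, the \emph{twist} $\C^\psi$ is obtained by multiplying the associativity constraint of $X_\lambda\ot X_\mu\ot X_\nu$ by $\psi(\lambda,\mu,\nu)$.

\medskip
\noindent\textbf{Crystal categories.} Let $K_m$ be the set of maximal vectors in all $m$-fold tensor products of the crystals $\B(\lambda)$. In the category $\Crys(\g)$, the multiplicity spaces of $X_\lambda\ot X_\mu$ have bases indexed by $K_2$. Each $x\in K_3$ labels one basis vector in each bracketing of a triple product, and the associativity constraint matches these two vectors. Multiplying by a scalar $\omega(x)\in\kk^\times$ (equal to $1$ if one of the three weights is $0$) gives a category $\Crys(\g)^\omega$ of type $\g$ exactly when
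\begin{equation}\label{eq:cocycle}
\omega(x_{123})\,\omega(x_{1,23,4})\,\omega(x_{234})=\omega(x_{12,3,4})\,\omega(x_{1,2,34})\qquad(x\in K_4).
\end{equation}
Here the subscripts indicate which factor is dropped or which two are merged, after which one passes to the maximal vector of the connected component. We call such an $\omega$ a \emph{crystal $3$-cocycle}. Rescaling the basis vectors changes it by a coboundary.

\medskip
\noindent\textbf{Quantum categories.} Write $[n]_i=(q_i^n-q_i^{-n})/(q_i-q_i^{-1})$, which is $n$ if $q_i=1$.

\begin{defn}
A \emph{quantum datum} $(q,\chi)$ consists of scalars $q_i\in\kk^\times$ and characters $\chi_i:P\to\kk^\times$. Either all $q_i$ equal $1$ or none is a root of unity, and
\begin{equation}\label{eq:datum}
\chi_i(\alpha_i)=1,\qquad \chi_i(\alpha_j)\chi_j(\alpha_i)=q_i^{-a_{ij}}q_j^{a_{ji}}\qquad(i,j\in I).
\end{equation}
\end{defn}

By symmetry, \eqref{eq:datum} implies $q_i^{2a_{ij}}=q_j^{2a_{ji}}$. Consider $P$-graded spaces with operators $E_i,F_i$ of degrees $\alpha_i,-\alpha_i$ such that
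\begin{equation}\label{eq:EF}
E_iF_j-F_jE_i=\delta_{ij}\,\chi_i(\mu)[\mu_i]_i\quad\text{in weight }\mu.
\end{equation}
Let $K_i^\pm$ act in weight $\mu$ by $\chi_i(\mu)q_i^{\pm\mu_i}$. By \eqref{eq:datum}, the operators $E_i\ot1+K_i^+\ot E_i$ and $F_i\ot K_i^-+1\ot F_i$ on a tensor product again satisfy \eqref{eq:EF}. Let $L(\lambda)$ be the irreducible highest weight module, and let $\Oi(q,\chi)$ be the category of direct sums of the $L(\lambda)$, $\lambda\in P^+$, with the usual finiteness conditions on weights. For $q_i=q^{s_i}$, with $(s_ia_{ij})$ symmetric, and $\chi_i=1$, this is the category $\Oi$ of $U_q(\g)$. The next statement is standard in that case, and we indicate why the usual proofs apply in general.

\begin{prop}\label{prop:model}
We have $\ch L(\lambda)=\ch L_\g(\lambda)$ for $\lambda\in P^+$, and $\Oi(q,\chi)$ is a category of type $\g$. For fixed $\beta$ and large $\lambda$, the space of noncommutative polynomials of degree $-\beta$ in the $F_i$ that kill the highest vector of $L(\lambda)$ is independent of $\lambda$.
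\end{prop}

\begin{proof}
If all $q_i=1$, choose characters $\phi_i$ with $\phi_i(\alpha_i)=1$ and $\phi_j(\alpha_i)=\phi_i(\alpha_j)\chi_i(\alpha_j)$. Then $E_i\phi_i^{-1}\chi_i^{-1}$ and $F_i\phi_i$ satisfy the classical relations, and \cite[Thms.~9.11, 10.4, 10.7]{Kac} apply.

Otherwise the $L(\lambda)$ are modules over the Hopf algebra $U$ obtained by factoring out the radical of the Drinfeld pairing. It has a quantum Casimir operator (\cite[\S6.1]{L}; see \cite{ARS} for this generality), whose eigenvalues on highest weight modules satisfy $c(\lambda)=q_i^{2\lambda_i}c(\lambda-\alpha_i)$. Choose a homomorphism $v:\kk^\times\to\mathbb Q$ with $v(q_i)>0$ for one $i$, hence for all $i$. Then $(\alpha_i,\alpha_j)=v(q_i)a_{ij}$ is an invariant form, and $c(\lambda)=c(\lambda-\beta)$ implies $2(\lambda+\rho,\beta)=(\beta,\beta)$. This gives complete reducibility as in \cite[Thm.~10.7]{Kac}. It also shows that $L(\lambda)$ agrees with the Verma module at a given level for large $\lambda$, which is the last assertion. In the same way, if $\lambda_i=0$ and the other $\lambda_j$ tend to infinity, then $e^{-\lambda}\ch L(\lambda)$ tends to $(1-e^{-\alpha_i})\ch U^-$. This series is therefore invariant under the $i$th reflection. So $e^\rho/\ch U^-$ is anti-invariant under the Weyl group, and the proof of \cite[Thm.~10.4]{Kac} yields the character formula.
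\end{proof}

\section{A Uniform Classification}\label{sec:main}

Let $\C$ be a category of type $\g$. Choose $\iota_{\lambda\mu}:X_{\lambda+\mu}\to X_\lambda\ot X_\mu$ and $p_{\lambda\mu}$ in the opposite direction with $p\iota=1$. For $i$-positive $\lambda,\mu$, choose nonzero morphisms
\[
\tau^i_{\lambda\mu}:X_{\lambda+\mu-\alpha_i}\to X_\lambda\ot X_\mu,\qquad
\sigma^i_{\lambda\mu}:X_\lambda\ot X_\mu\to X_{\lambda+\mu-\alpha_i}.
\]
We omit indices determined by the context, and also write $\iota,p$ for the iterated maps. When $i$ is fixed we put $\alpha=\alpha_i$, $\Lambda=\Lambda_i$, $Y=X_\Lambda$ and $\gamma=2\Lambda-\alpha$, which is $i$-neutral. On $Y\ot Y\ot Y$ we obtain scalars
\begin{equation}\label{eq:Z}
Z=p(1\ot\sigma)(\tau\ot1)\iota,\qquad Z'=p(\sigma\ot1)(1\ot\tau)\iota,\qquad z_i=\frac{ZZ'}{(\sigma\tau)^2}.
\end{equation}
The number $z_i$ depends on none of the choices and is unchanged by twisting. We call the vertex $i$ \emph{frozen} if $z_i=0$ and \emph{melted} otherwise.

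\begin{thm}\label{thm:main}
Let $\C$ be a category of type $\g$. Exactly one of the following holds.
\begin{itemize}
\item[(1)] Every vertex is frozen, and $\C$ is monoidally equivalent to $\Crys(\g)^\omega$ for a crystal $3$-cocycle $\omega$, unique up to coboundaries.
\item[(2)] Every vertex is melted, and $\C$ is monoidally equivalent to $\Oi(q,\chi)^\psi$ for a quantum datum $(q,\chi)$ satisfying \eqref{eq:zq} and a $3$-cocycle $\psi$ on $P/Q$.
\end{itemize}
\end{thm}

\begin{exs}
(1) For $\g=\mathfrak{sl}_2$, the scalars $Z,Z'$ are the zigzags of the Temperley--Lieb category with loop value $\sigma\tau$. The frozen case is the category with vanishing zigzags discussed in \cite{EP}.

(2) For $\g$ of finite type, or simply laced, the $q_i$ in case (2) can be chosen of the form $q^{s_i}$.

(3) For $\g$ of type $\mathrm A_1^{(1)}$, condition \eqref{eq:datum} allows $q_1^2=\pm q_0^2$. The minus sign gives categories with $z_0\ne z_1$. They are not twists of the category $\Oi$ of $U_q(\widehat{\mathfrak{sl}}_2)$.
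\end{exs}

The proof uses the following operators. Put
\[
H(\kappa,\nu;V)=\Hom(X_\nu,X_\kappa\ot V).
\]
We say that an element $f$ of this space has \emph{base} $\kappa$ and \emph{weight} $\nu-\kappa$. For $a:X_{\nu'}\to W\ot X_\nu$ and $b:W\ot X_\kappa\to X_{\kappa'}$, define
\[
R_W(a,b)f=(b\ot1)(1\ot f)a\in H(\kappa',\nu';V),\qquad R_\eta=R_{X_\eta}.
\]
These operators are natural in $V$. For $V=X_\lambda$ the $R_\eta(a,b)$ are the matrix blocks of the associativity constraint of $X_\eta\ot X_\kappa\ot X_\lambda$. For $f\in H(\kappa,\nu;V)$ and $g\in H(\nu,\nu';V')$ put $f*g=(f\ot1)g$. This product decomposes $H(\kappa,\nu';V\ot V')$ as a direct sum over $\nu$. Inserting a resolution $1=\sum cc^*$ of the identity into simple summands gives
\begin{align}
R_{W'}(a',b')R_W(a,b)&=R_{W'\ot W}(A,B)=\textstyle\sum_cR\big((c^*\ot1)A,B(c\ot1)\big),\label{eq:comp}\\
R_W(a,b)(f*g)&=\textstyle\sum_cR_W(c,b)f*R_W(a,c^*)g.\label{eq:prod}
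\end{align}
In \eqref{eq:comp}, $A=(1\ot a)a'$, $B=b'(1\ot b)$, and $c$ runs over the summands of $W'\ot W$. In \eqref{eq:prod} it runs over those of $W\ot X_\nu$. We set
\[
T_\eta=R_\eta(\iota,p),\quad \Phi_i=R_{\Lambda_i}(\tau^i,p),\quad \Psi_i=R_{\Lambda_i}(\iota,\sigma^i),\quad \bar T_i=R_{\Lambda_i}(\tau^i,\sigma^i),
\]
an operator being zero if its $\tau$ or $\sigma$ does not exist. Thus $T_\eta$ and $\bar T_i$ preserve weights, $\Phi_i$ lowers them by $\alpha_i$, and $\Psi_i$ raises them by $\alpha_i$.

The sign $\doteq$ means equality up to a nonzero scalar depending only on the weights involved. We have $T_{\eta'}T_\eta\doteq T_{\eta'+\eta}$. Let $\M(V)_\mu$ be the direct limit of the spaces $H(N\rho,N\rho+\mu;V)$ under $T_\rho$. Every $f$ has a class $\cl f\in\M(V)$, defined up to such a scalar, and $\cl{T_\eta f}\doteq\cl f$. The class $v_\lambda$ of the identity in $H(0,\lambda;X_\lambda)$ is nonzero, and
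\begin{equation}\label{eq:bound}
\dim\M(X_\lambda)_\mu\le\dim L_\g(\lambda)_\mu,
\end{equation}
since the same bound holds for each $H(\kappa,\kappa+\mu;X_\lambda)$.

The theorem follows from Propositions \ref{prop:together}, \ref{prop:lines} and \ref{prop:melt}.

\section{The vertices melt together}\label{sec:together}

\begin{lem}\label{lem:neutral}
If $\eta$ is $i$-neutral, then $T_\eta$ is bijective at the levels $n\alpha_i$, and it commutes with $\Phi_i,\Psi_i,\bar T_i$ up to nonzero scalars. For $j\ne i$ we have $\Psi_j\Phi_i\doteq\Phi_i\Psi_j$.
\end{lem}

\begin{proof}
No product with $X_\eta$ has a summand of level $n\alpha_i$, $n>0$. This proves the first claim. It also shows that $S(\eta,\Lambda,\kappa)_\alpha$ and $S(\Lambda,\eta,\kappa)_\alpha$ are at most one-dimensional and lie in the Cartan part of the first two factors. By \eqref{eq:comp}, the two orders of composition therefore give nonzero multiples of the same operator $R_{\eta+\Lambda}(a,b)$. In the last claim this operator is $R_{\Lambda_i+\Lambda_j}(\tau^i,\sigma^j)$.
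\end{proof}

\begin{lem}\label{lem:frozen}
If $i$ is frozen, then $Z=Z'=0$, and
\begin{equation}\label{eq:frozen}
\Phi_iT_\Lambda=0,\quad \bar T_iT_\Lambda\doteq T_\gamma,\quad \bar T_i\Phi_i=0,\quad
\Psi_iR_\Lambda(a,p)\doteq R_\gamma(\Psi_ia,p).
\end{equation}
At the levels $n\alpha_i$, the operator $\Psi_i$ vanishes and every $T_\eta$ is injective.
\end{lem}

\begin{proof}
Consider $p(\sigma\ot\sigma)(1\ot\tau\ot1):Y\ot X_\gamma\ot Y\to X_{2\gamma}$. Composing $\tau$ with the left $\sigma$ first shows that this map is nonzero exactly when $Z'\ne0$. Using the right $\sigma$ gives the same statement for $Z$. Hence $Z=Z'=0$.

Next we show that on $Y\ot Y\ot X_\kappa$
\begin{equation}\label{eq:coincide}
(\tau\ot1)\iota\doteq(1\ot\iota)\tau,\qquad p(\sigma\ot1)\doteq\sigma(1\ot p).
\end{equation}
Embed $X_\kappa$ in $Y^{\ot n}\ot X_\eta$ with $\eta$ neutral. In $Y^{\ot(n+2)}\ot X_\eta$, let $\tau_k$ and $\sigma_k$ ($0\le k\le n$) be the morphisms of level $\alpha$ given by $\tau$ and $\sigma$ on the factors $k+1,k+2$. Then $\sigma_k\tau_l\ne0$ only for $k=l$. The level $\alpha$ part of $Y^{\ot(n+1)}\ot X_\eta$ has multiplicity $n$, so it is detected by $\sigma_1,\dots,\sigma_n$. These kill $\tau_0$, so $\tau_0$ lands in $Y\ot X_{\Lambda+\kappa}$. This is the first relation, and the second is dual.

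Substituting \eqref{eq:coincide} in \eqref{eq:comp} gives \eqref{eq:frozen}; for the third relation note that $S(\gamma,\nu)_\alpha=0$. Also $\Psi_i\iota=0$, and $\Psi_i\tau_{\Lambda\nu}=0$ by \eqref{eq:coincide}. Since the associativity constraint is invertible, $H(\Lambda+\kappa,\cdot\,;V)$ is spanned by the images of the $R_\Lambda(a,p)$. At level $n\alpha$ only $a=\iota,\tau$ occur, so $\Psi_i=0$ there. At that level the only components of $(1\ot f)\iota$ are $T_\Lambda f$ and $\Psi_if$. Hence $T_\Lambda$ is injective, and Lemma \ref{lem:neutral} handles the remaining $T_\eta$.
\end{proof}

Now let $i$ be melted. For $i$-positive $\lambda,\mu$, define morphisms of level $\alpha$ from $\tau=\tau_{\Lambda\Lambda}$ and $\sigma=\sigma_{\Lambda\Lambda}$ by
\[
\tilde\tau_{\lambda\mu}=(p\ot p)(1\ot\tau\ot1)\iota_{\lambda-\Lambda,\gamma,\mu-\Lambda},\qquad
\tilde\sigma_{\lambda\mu}=p_{\lambda-\Lambda,\gamma,\mu-\Lambda}(1\ot\sigma\ot1)(\iota\ot\iota).
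\]
For all dominant $\eta$, the definition gives
\begin{equation}\label{eq:stable}
(p\ot1)(1\ot\tilde\tau_{\lambda\mu})\iota\doteq\tilde\tau_{\eta+\lambda,\mu},\qquad
(1\ot p)(\tilde\tau_{\lambda\mu}\ot1)\iota\doteq\tilde\tau_{\lambda,\mu+\eta},
\end{equation}
and dually for $\tilde\sigma$. Substituting these shows that, up to nonzero factors, the scalars
\begin{equation}\label{eq:Zmu}
Z(\mu)=p(1\ot\tilde\sigma_{\mu\nu})(\tilde\tau_{\lambda\mu}\ot1)\iota,\qquad
Z'(\mu)=p(\tilde\sigma_{\lambda\mu}\ot1)(1\ot\tilde\tau_{\mu\nu})\iota
\end{equation}
do not depend on the $i$-positive weights $\lambda,\nu$. In particular $Z(\Lambda)$ and $Z'(\Lambda)$ are nonzero. Hence all $\tilde\tau_{\lambda\Lambda}$ are nonzero, and $\cl{\tau_{\lambda\Lambda}}\ne0$ by \eqref{eq:stable}.

\begin{lem}\label{lem:negative}
Let $i$ be melted and $f\in H(\kappa,\nu;V)$ with $\kappa_i>\nu_i$. If $\Psi_if=0$, then $\cl f=0$.
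\end{lem}

\begin{proof}
Since $Z(\Lambda)\ne0$, we have $R_{Y\ot Y}\big((\tau\ot1)\iota,\,p(1\ot\sigma)\big)\doteq T_\gamma$. Expanding $(\tau\ot1)\iota$ in terms of $(1\ot\tau)\iota$ and $(1\ot\iota)\tau$ expresses $T_\gamma f$ as a combination of $T_\Lambda\bar T_if$ and $\Phi_i\Psi_if$. If $\nu_i=0$, both vanish. If $\nu_i>0$, it suffices by induction on $\nu_i$ to show $\Psi_i\bar T_if=0$. The morphism $\sigma(1\ot\sigma)$ of level $2\alpha$ on $Y\ot Y\ot X_\kappa$ factors through $p\ot1$. So $\Psi_i\bar T_i$ and $\bar T_i\Psi_i$ are both multiples of one operator $R_{2\Lambda}(\tau,b)$. For $\bar T_i\Psi_i$ the multiple is nonzero, because $Z(\Lambda)\ne0$ means that $(1\ot\iota)\tau$ is not proportional to $(\tau\ot1)\iota$.
\end{proof}

\begin{prop}\label{prop:together}
Either all vertices are frozen or all are melted.
\end{prop}

\begin{proof}
Otherwise there are a frozen $i$ and a melted $j$ with $a_{ij}<0$. Write $Y=X_{\Lambda_j}$ and $\gamma=2\Lambda_j-\alpha_j$. If $g$ has level in $\mathbb N\alpha_j$ and $i$-positive base, it is in the image of $T_{\Lambda_i}$ by Lemma \ref{lem:neutral}. Then \eqref{eq:frozen} gives
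\begin{equation}\label{eq:g}
\Phi_ig=0,\qquad\cl{\bar T_ig}\doteq\cl g.
\end{equation}

Fix $n>-a_{ji}$ and an $i$-neutral $\kappa$ with $\kappa_j\ge n$. Let $t=\tau^j_{\kappa\Lambda_j}\in H(\kappa,\kappa+\Lambda_j-\alpha_j;Y)$; note that $\kappa+\Lambda_j-\alpha_j$ is $i$-positive. We claim that $\cl{\Phi_it}\ne0$. By \eqref{eq:prod} and \eqref{eq:g}, we have $\Phi_i(t*\iota)\doteq\Phi_it*\iota$ in $Y\ot Y$. The morphism $\sigma^j:Y\ot Y\to X_\gamma$ carries $t*\iota$ to a nonzero multiple of $\iota_{\kappa\gamma}$, since $j$ is melted. But $\Phi_i\iota_{\kappa\gamma}\doteq T_\kappa\tau^i_{\Lambda_i\gamma}$ has nonzero class by Lemmas \ref{lem:neutral} and \ref{lem:frozen}. The claim follows by naturality.

By \eqref{eq:prod}, $T_\eta(f*g)$ is $T_\eta f*T_\eta g$ plus terms whose first factor has greater level. So a sum of $f*g$ and such terms has nonzero class if $f$ and $g$ do. In $Y^{\ot n}$ take $f=t*g$, where $g$ is a product of $n-1$ vectors of the form $\tau^j$. Then $\cl g\ne0$. By \eqref{eq:g}, $\Phi_if$ has leading term $\Phi_it*\bar T_ig$, so $\cl{\Phi_if}\ne0$. On the other hand $\Psi_jf$ has $i$-positive base, so $\Psi_j\Phi_if\doteq\Phi_i\Psi_jf=0$. The weight of $\Phi_if$ takes the value $-n-a_{ji}<0$ on $h_j$. This contradicts Lemma \ref{lem:negative}.
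\end{proof}

\section{Frozen categories are crystal categories}\label{sec:frozen}

In this section all vertices are frozen. For $c\in\B(\lambda)$ write $|c|=\lambda-\wt c$.

\begin{prop}\label{prop:lines}
There are decompositions into lines
\[
H(\kappa,\kappa+\lambda-\beta;X_\lambda)=\bigoplus\ell_\kappa(c)\qquad(c\in\B(\lambda),\ |c|=\beta,\ \varepsilon(c)\le\kappa)
\]
with the following property. Put $\ell_\eta(c\ot c')=\ell_\eta(c)*\ell_{\eta+\wt c}(c')$. Let $f:X_\nu\to X_\kappa\ot X_\lambda$ span $\ell_\kappa(c)$, and let $e:\B(\nu)\to\B(\kappa)\ot\B(\lambda)$ be the embedding with $e(u_\nu)=u_\kappa\ot c$. Then
\begin{equation}\label{eq:mono}
(1\ot f)\,\ell_\eta(a)=\ell_\eta(e(a))\qquad(a\in\B(\nu),\ \varepsilon(a)\le\eta).
\end{equation}
\end{prop}

Equation \eqref{eq:mono} says that the associativity constraint permutes lines by the crystal rule. Choosing a vector in each line therefore identifies $\C$ with some $\Crys(\g)^\omega$. By \eqref{eq:rules1} and \eqref{eq:rules2} below, the lines are determined by $\C$, so $\omega$ is unique up to coboundaries. Thus the proposition proves Theorem \ref{thm:main}\,(1).

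\begin{proof}
We induct on the height of the total level $\beta=|c|+|a|$, the case $\beta=0$ being trivial. The induction is carried out for all frozen categories of type $\g$ at once. These include $\C^{\rm op}$, in which composition is reversed, and $\C^{\rm rev}$, in which the tensor product is reversed.

The cases $a=u_\nu$ and $a=\tilde f_iu_\nu$ of \eqref{eq:mono} give the following rules. If $|c|<\beta$, then on $\ell_\kappa(c)$
\begin{equation}\label{eq:rules1}
T_\eta\ell_\kappa(c)=\ell_{\kappa+\eta}(c),\qquad R_\eta(\iota,b)=0\ \text{ if $b$ has nonzero level}.
\end{equation}
If $|c|+\alpha_i<\beta$, then $R_{\Lambda_i}(\tau^i,b)$ kills $\ell_\kappa(c)$ unless $b$ has level $0$ or $\alpha_i$, and
\begin{equation}\label{eq:rules2}
\begin{array}{lll}
\Phi_i\ell_\kappa(c)=\ell_{\kappa+\Lambda_i}(\tilde f_ic),&\bar T_i\ell_\kappa(c)=0&\text{if }\kappa_i=\varepsilon_i(c),\\[2pt]
\Phi_i\ell_\kappa(c)=0,&\bar T_i\ell_\kappa(c)=\ell_{\kappa+\Lambda_i-\alpha_i}(c)&\text{if }\kappa_i>\varepsilon_i(c).
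\end{array}
\end{equation}
In particular the $T_\eta$ are injective below level $\beta$, and there $\M(X_\lambda)$ is the direct sum of the lines $\ell(c)=\cl{\ell_\kappa(c)}$. We also use one fact about crystals:
\begin{equation}\label{eq:first}
\parbox{0.85\textwidth}{if $c\mapsto c'\ot c''$ under $\B(\lambda+\mu)\to\B(\lambda)\ot\B(\mu)$, if $\lambda_j>0$, and if $\alpha_j$ occurs in $|c|$, then $c'\ne u_\lambda$.}
\end{equation}
Indeed, when $\tilde f_j$ is first applied, the second factor has $\varepsilon_j=0$.

\step1 \emph{Each $\Psi_i$ vanishes at level $\beta$.}

By Lemma \ref{lem:frozen} we may assume that some $\alpha_j$ with $j\ne i$ occurs in $\beta$. Since $\Psi_i$ commutes with $T_{\Lambda_j}$ up to a scalar, and $T_{\Lambda_j}$ is injective at level $\beta-\alpha_i$, we may assume that the base $\Lambda_i+\kappa$ has $\kappa_j>0$. The space in question is spanned by vectors $R_{\Lambda_i}(a,p)f$, and $\Psi_i$ sends such a vector to a multiple of $R_\gamma(\Psi_ia,p)f$. If $a$ has level less than $\beta$, then $\Psi_ia=0$. If $a$ has level $\beta$, we may take $f=\iota_{\kappa\lambda}$. Then $R_\gamma(\Psi_ia,p)f=0$ by \eqref{eq:first} and by \eqref{eq:mono} at level $\beta-\alpha_i$.

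\step2 \emph{Let $f$ have level $\beta$. Then $R_\eta(\iota,b)f=0$ if the level of $b$ is neither $0$ nor $\beta$.}

Regard $b:X_\eta\ot X_\kappa\to X_{\kappa'}$ as an element of $H(\eta,\kappa';X_\kappa)$ in $\C^{\rm op}$. The operators of that category are $T'b=p(1\ot b)(\iota\ot1)$ and $\Phi_i'b=\sigma^i(1\ot b)(\iota\ot1)$. Call $b$ \emph{reachable} if its class is a sum of classes $\cl{\Phi'_ib'}$. By induction, $b$ is reachable when its level lies strictly between $0$ and $\beta$. By \eqref{eq:comp},
\[
T_{\eta'}R(\iota,b)\doteq R(\iota,T'_{\eta'}b),\qquad \Psi_iR(\iota,b')\doteq R(\iota,\Phi_i'b').
\]
The operator $\Psi_i$ vanishes at all levels up to $\beta$, and $T_{\eta'}$ is injective below $\beta$. Hence $R_\eta(\iota,b)f=0$ for every reachable $b$.

\step3 \emph{Let $|c|+\alpha_i=\beta$. Then the rules \eqref{eq:rules2} and the statement preceding them hold, except possibly for the formula $\Phi_i\ell_\kappa(c)=\ell_{\kappa+\Lambda_i}(\tilde f_ic)$.}

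If $\kappa_i>\varepsilon_i(c)$, then $\ell_\kappa(c)$ is in the image of $T_{\Lambda_i}$, and we apply \eqref{eq:frozen}. If $\kappa_i=\varepsilon_i(c)>0$, a translate of $\ell_\kappa(c)$ by an $i$-neutral weight is in the image of $\Phi_i$, so $\bar T_i\ell_\kappa(c)=0$.

Now let $f\in\ell_\kappa(c)$, and let $b:X_{\Lambda_i}\ot X_\kappa\to X_{\kappa'}$ have level $s\ne0,\alpha_i$. If $s=\beta$, Step 2 for $(\C^{\rm rev})^{\rm op}$ states that $p(b\ot1)(1\ot f)=0$, whence $R_{\Lambda_i}(\tau,b)f=0$. If $s<\beta$, we may assume that $b$ spans a line $\ell_{\Lambda_i}(d)$ of $\C^{\rm op}$. Then $\varepsilon_i(d)=1$ and $\tilde e_id\ne u_\kappa$. For a suitable $i$-neutral $\eta$ we have $T'_\eta b=\Phi_i'b'$ with $b'\in\ell_\eta(\tilde e_id)$. As in Lemma \ref{lem:neutral},
\[
T_\eta R_{\Lambda_i}(\tau,b)f\doteq R_{\eta+\Lambda_i}(\tau,T'_\eta b)f\doteq\bar T_iR_\eta(\iota,b')f,
\]
which is zero by \eqref{eq:rules1}. Injectivity of $T_\eta$ completes this step.

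Consequently, \eqref{eq:prod} has only two terms for $\Phi_i$ and one term for $T_\eta$. Let $x=c\ot c'$ have level at most $\beta-\alpha_i$, and let $\varepsilon(x)\le\kappa$ with $\kappa_i=\varepsilon_i(x)$. The second factor then has a base whose $i$th component is $\max(\varphi_i(c),\varepsilon_i(c'))$. Omitting the bases, we obtain
\begin{equation}\label{eq:tensor}
\Phi_i\ell_\kappa(x)=\begin{cases}\Phi_i\ell(c)*\ell(c')&\text{if }\varphi_i(c)>\varepsilon_i(c'),\\
\ell(c)*\Phi_i\ell(c')&\text{otherwise.}\end{cases}
\end{equation}
Moreover,
\begin{equation}\label{eq:Tdiag}
T_\eta(f*g)=T_\eta f*T_\eta g\quad\text{if $g$ has level less than }\beta.
\end{equation}

\step4 \emph{Construction of the lines at level $\beta$.}

For $c\in\B(\lambda)$ with $|c|=\beta$ and $\varepsilon_i(c)>0$, put $\ell^i(c)=\cl{\Phi_i\ell_\kappa(\tilde e_ic)}$, where $\varepsilon(\tilde e_ic)\le\kappa$ with equality at $i$. By Lemma \ref{lem:neutral} this does not depend on $\kappa$. We claim that $\ell^i(c)$ is a line $\ell(c)$ independent of $i$, and that these lines are linearly independent. By \eqref{eq:bound} they then decompose $\M(X_\lambda)_{\lambda-\beta}$.

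If $\beta=n\alpha_i$, there is at most one $c$. For $f$ spanning $\ell_\kappa(\tilde e_ic)$, the nonzero vector $(1\ot f)\tau$ has only the component $\Phi_if$, by Step 3. Its class is nonzero by Lemma \ref{lem:frozen}.

Otherwise let $\alpha_j\ne\alpha_k$ occur in $\beta$, and suppose first that $\lambda_j,\lambda_k>0$. Embed $X_\lambda$ in $X_{\Lambda_j}\ot X_{\lambda-\Lambda_j}$, and let $c\mapsto c'\ot c''$ be the corresponding map of crystals. By \eqref{eq:first}, $|c'|\ne0$. Let $D_j$ be the set of $c$ with $|c''|=0$. We use \eqref{eq:mono} at level $\beta-\alpha_i$, naturality of $\Phi_i$, and \eqref{eq:tensor}. They show that for $c\notin D_j$ the image of $\ell^i(c)$ is $\ell(c')*\ell(c'')$, in which both factors have level less than $\beta$. For $c\in D_j$ the image lies in the block where the first factor has level $\beta$. By \eqref{eq:Tdiag}, these blocks remain independent in the limit.

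Thus for $c\notin D_j$ the space $\ell^i(c)$ is a line independent of $i$, and $c$ takes part in no linear relation. The same holds for $c\notin D_k$. If $c\in D_j$, then in any expression of $c$ as a word applied to $u_\lambda$, every letter acts on $\B(\Lambda_j)$, so the first one is $\tilde f_j$. Hence $D_j\cap D_k=\emptyset$, and the claim follows. Projecting $\ell_\kappa(c'\ot c'')$ to $X_\lambda$ shows in addition that $\ell(c)$ comes from every base $\kappa\ge\varepsilon(c)$.

For arbitrary $\lambda$ put $\mu=\Lambda_j+\Lambda_k$. Each $c\ot u_\mu$ is the image of an element $\hat c\in\B(\lambda+\mu)$ with $\varepsilon(\hat c)=\varepsilon(c)$. By \eqref{eq:tensor}, the embedding $X_{\lambda+\mu}\to X_\lambda\ot X_\mu$ carries $\ell(\hat c)$ to $\ell^i(c)*\iota$. The claim for $\lambda$ follows from the claim for $\lambda+\mu$.

\step5 \emph{Proof of \eqref{eq:mono} at level $\beta$.}

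By Step 4 for $\C^{\rm op}$, every $b$ of level $\beta$ is reachable. The argument of Step 2 now shows that $(1\ot f)\iota$ has the single component $T_\eta f$ when $f$ has level $\beta$. So $T_\eta$ is injective at level $\beta$, and \eqref{eq:Tdiag} holds there too.

It follows that $\ell(c)$ comes from every base $\kappa\ge\varepsilon(c)$. For $\beta=n\alpha_i$ this is a dimension count, and in the last case of Step 4 it follows from the statement for $\hat c$. Let $\ell_\kappa(c)$ be the preimage of $\ell(c)$. By counting, these lines decompose $H(\kappa,\kappa+\lambda-\beta;X_\lambda)$. All the rules \eqref{eq:rules1} and \eqref{eq:rules2} now hold up to level $\beta$. By \eqref{eq:tensor} and \eqref{eq:Tdiag}, the rules for $T_\eta$ and $\Phi_i$ also hold for the lines $\ell_\kappa(c\ot c')$.

Equation \eqref{eq:mono} is a tautology for $a=u_\nu$ and $\eta=0$. Since $T$ is natural and injective, its validity for one $\eta\ge\varepsilon(a)$ is equivalent to its validity for all. Since $\Phi_i$ is natural, it passes from $a$ to $\tilde f_ia$ as long as the total level is at most $\beta$. This completes the induction.
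\end{proof}

\section{Melted categories are quantum categories}\label{sec:melt}

\begin{prop}\label{prop:melt}
If all vertices are melted, then a twist of $\C$ is monoidally equivalent to $\Oi(q,\chi)$ for a quantum datum satisfying \eqref{eq:zq}.
\end{prop}

\begin{proof}
\step1 \emph{After twisting, we may assume that $(\iota\ot1)\iota=(1\ot\iota)\iota$.}

The ratio of the two sides is a $3$-cocycle $\xi$ on $P^+$. We have $H^3(P^+,\kk^\times)=\Hom(\bigwedge^3P,\kk^\times)$. So after rescaling the $\iota$ we may assume that $\xi$ is a tricharacter, and its class is its alternation $\operatorname{Alt}\xi$. If $\operatorname{Alt}\xi$ descends to $P/Q$, it is the alternation of a tricharacter of $P/Q$, and a twist removes it. It therefore suffices to show $\operatorname{Alt}\xi(\eta,\alpha,\cdot)=1$ for each $i$ and each $i$-neutral $\eta$, because these $\eta$ generate a subgroup of $P$ with cyclic quotient.

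Move $X_\eta$ across a tensor product from left to right by the maps $\iota_{\lambda\eta}p_{\eta\lambda}$. This defines an automorphism of each space $S(\lambda,\dots,\mu)_\beta$ with $\beta\in\{0,\alpha\}$, compatibly with composition. It multiplies $\iota_{\lambda\mu}$ by the bicharacter
\[
a(\lambda,\mu)=\xi(\lambda,\eta,\mu)\,\xi(\eta,\lambda,\mu)^{-1}\xi(\lambda,\mu,\eta)^{-1},
\]
which satisfies $a(\mu,\lambda)/a(\lambda,\mu)=\operatorname{Alt}\xi(\eta,\lambda,\mu)$. Write its eigenvalue on $\tau_{\lambda\mu}$ as $a(\lambda,\mu)e(\lambda,\mu)$. In $S(\lambda,\mu,\nu)_\alpha$, the vectors $(\tau\ot1)\iota$, $(\iota\ot1)\tau$, $(1\ot\iota)\tau$, $(1\ot\tau)\iota$ then have, up to a common factor, the eigenvalues
\[
e(\lambda,\mu)/a(\alpha,\nu),\qquad e(\lambda+\mu,\nu),\qquad e(\lambda,\mu+\nu),\qquad e(\mu,\nu)/a(\lambda,\alpha).
\]
For $(\Lambda,\Lambda,\Lambda)$ the first and last agree, since $Z\ne0$. Thus $a(\alpha,\Lambda)=a(\Lambda,\alpha)$. For neutral $\nu$, the spaces belonging to $(\nu,\Lambda,\Lambda)$, $(\Lambda,\nu,\Lambda)$, $(\Lambda,\Lambda,\nu)$ are lines. Comparing eigenvalues in them gives $a(\nu,\alpha)=a(\alpha,\nu)$, as required.

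From now on $T_{\eta'}T_\eta=T_{\eta'+\eta}$, classes $\cl f$ are canonical, the relations \eqref{eq:stable} are equalities, and the scalars \eqref{eq:Zmu} depend only on $\mu$.

\step2 \emph{For each $i$ there are $q_i$ and a character $\chi_i$ such that, after rescaling $\sigma_{\Lambda\Lambda}$ and writing $[\lambda]=[\lambda_i]_i$,}
\begin{equation}\label{eq:normal}
N(\lambda,\mu):=\tilde\sigma_{\lambda\mu}\tilde\tau_{\lambda\mu}=\frac{[\lambda+\mu]}{[\lambda][\mu]},\qquad
Z(\mu)=-\frac{\chi_i(\mu)^{-1}}{[\mu]},\qquad Z'(\mu)=-\frac{\chi_i(\mu)}{[\mu]}.
\end{equation}

At levels at most $\alpha$, the Cartan projector of $X_\lambda\ot X_\mu$ is the identity if one weight is neutral, and is $1-\tilde\tau\tilde\sigma/N(\lambda,\mu)$ if $N(\lambda,\mu)\ne0$. Combine this with \eqref{eq:stable}. The first case shows that $N(\lambda,\mu)$ depends only on $\lambda_i,\mu_i$. The second gives, whenever the denominators are nonzero,
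\begin{gather*}
N(\lambda+\mu,\nu)=N(\mu,\nu)-\frac{Z(\mu)Z'(\mu)}{N(\lambda,\mu)},\qquad
N(\lambda,\mu+\nu)=N(\lambda,\mu)-\frac{Z(\mu)Z'(\mu)}{N(\mu,\nu)},\\
Z(\mu+\nu)=-\frac{Z(\mu)Z(\nu)}{N(\mu,\nu)},\qquad Z'(\mu+\nu)=-\frac{Z'(\mu)Z'(\nu)}{N(\mu,\nu)}.
\end{gather*}
If $Z(\mu)Z'(\mu)\ne0$, then $\tilde\tau_{\lambda\mu}$ and $\tilde\sigma_{\lambda\mu}$ are nonzero, so $N(\lambda,\mu)\ne0$. By induction this applies to every $\mu=n\Lambda$, and hence $N$ never vanishes.

Rescale $\sigma$ so that $Z(\Lambda)Z'(\Lambda)=1$, and write $N(\Lambda,\Lambda)=q_i+q_i^{-1}$. This gives \eqref{eq:zq}. The recursions yield the formula for $N$, the inequality $[n]_i\ne0$ for $n>0$, and $Z(\mu)Z'(\mu)=[\mu]^{-2}$. They also show that $-[\mu]Z(\mu)$ is multiplicative, which defines $\chi_i$. We may replace $q_i$ by $\pm q_i^{\pm1}$, so we take $q_i=1$ if $q_i^2=1$. Otherwise $q_i$ is not a root of unity. Henceforth $\tau=\tilde\tau$ and $\sigma=\tilde\sigma$.

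\step3 \emph{The space $\M(V)$ carries natural operators satisfying \eqref{eq:EF}.}

For $i$-positive $\eta$ put $\Phi_\eta=R_\eta(\tau^i,p)$ and $\Psi_\eta=R_\eta(\iota,\sigma^i)$. Let $f\in H(\kappa,\nu;V)$ and $\zeta=\eta'+\eta$. From \eqref{eq:comp}, \eqref{eq:stable} and \eqref{eq:normal} we get
\[
T_{\eta'}\Phi_\eta=\Phi_\zeta,\quad T_{\eta'}\Psi_\eta=\Psi_\zeta,\quad
\Phi_{\eta'}T_\eta=\frac{[\nu]}{\chi_i(\eta)[\eta+\nu]}\Phi_\zeta,\quad
\Psi_{\eta'}T_\eta=\frac{\chi_i(\eta)[\kappa]}{[\eta+\kappa]}\Psi_\zeta.
\]
Hence the formulas
\begin{equation}\label{eq:defEF}
F_i\cl f=\chi_i(\nu)[\nu]\cl{\Phi_\eta f},\qquad E_i\cl f=-\chi_i(\kappa)^{-1}[\kappa]\cl{\Psi_\eta f},
\end{equation}
for $i$-positive $\nu$ and $\kappa$ respectively, define operators on $\M(V)$ that do not depend on $\eta$.

Take $\Psi$ at the vertex $i$ and $\Phi$ at the vertex $j$, with all weights large, and put $G=\cl{R_\zeta(\tau^j,\sigma^i)f}$. In \eqref{eq:comp} only the Cartan part contributes, together with the level $\alpha_i$ summand when $i=j$. We obtain
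\begin{align*}
\cl{\Psi_{\eta'}\Phi_\eta f}&=\chi_i(\eta)\Big(\frac{[\kappa]_i}{[\eta+\kappa]_i}G-\delta_{ij}\frac{[\zeta+\kappa]}{[\eta+\kappa][\zeta]}\cl f\Big),\\
\cl{\Phi_{\eta'}\Psi_\eta f}&=\chi_j(\eta)^{-1}\Big(\frac{[\nu]_j}{[\eta+\nu]_j}G-\delta_{ij}\frac{[\zeta+\nu]}{[\eta+\nu][\zeta]}\cl f\Big).
\end{align*}
The terms in $G$ cancel in $E_iF_j-F_jE_i$. Since $[\nu][\zeta+\kappa]-[\kappa][\zeta+\nu]=[\zeta][\nu-\kappa]$, what remains is \eqref{eq:EF}.

\step4 \emph{The $q_i$ can be chosen so that $(q,\chi)$ is a quantum datum. Then $\M(X_\lambda)\cong L(\lambda)$.}

In $\M(X_{\Lambda_i})$ we have $F_iv_{\Lambda_i}\ne0$ by \eqref{eq:EF}, and $F_i^2v_{\Lambda_i}=0$ by \eqref{eq:bound}. Applying $E_i$ gives $\chi_i(\alpha_i)=1$. So $E_i\chi_i^{-1}$ and $F_i$ make $\M(X_\lambda)$ a sum of finite-dimensional $U_{q_i}(\mathfrak{sl}_2)$-modules.

For $j\ne i$ put $s=-a_{ij}$, $r=-a_{ji}$ and $y=\chi_i(\alpha_j)\chi_j(\alpha_i)$. Choose a character $\phi$ with $\phi(\alpha_i)=\chi_i(\alpha_j)$. Then $F'=F_j\phi$ commutes with $E_i\chi_i^{-1}$. So does the Serre element $\sum_k(-1)^k{s+1\brack k}_iF_i^{s+1-k}F'F_i^k$. It has negative $h_i$-weight and therefore vanishes. Apply it to $v_\lambda$ with $\lambda_i>s$, and then apply $E_j$. As $F_i^{s+1}v_\lambda\ne0$, we find
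\[
\sum_k(-1)^k{s+1\brack k}_iy^{-k}\,[\lambda_j+kr]_j=0\qquad\text{for all }\lambda_j\ge0.
\]
For $s=0$ this says $y=1$. Let $s>0$. The polynomial $\sum_k(-1)^k{s+1\brack k}_ix^k$ has the roots $q_i^s,q_i^{s-2},\dots,q_i^{-s}$. If $q_j=1$, then $y^{-1}$ is a multiple root, so $q_i=1$ and $y=1$. By connectedness, either all $q_i$ equal $1$, and we are done, or none does.

In the latter case $y^{-1}q_j^{r}$ and $y^{-1}q_j^{-r}$ are distinct roots, so $q_j^{2r}=q_i^{2l}$ with $0<|l|\le s$. Choose $v:\kk^\times\to\mathbb Q$ nonzero on one $q_i$, hence on all, and invert some $q_i$ so that all $v(q_i)>0$. Then $rv(q_j)\le sv(q_i)$, and by symmetry equality holds. So $l=s$ and $y^{-1}q_j^{\pm r}=q_i^{\pm s}$, which gives \eqref{eq:datum}.

The vector $v_\lambda$ generates a highest weight module with quotient $L(\lambda)$. By \eqref{eq:bound} and Proposition \ref{prop:model}, $\M(X_\lambda)\cong L(\lambda)$.

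\smallskip
Let $\D=\Oi(q,\chi)$. It satisfies \eqref{eq:normal} with the same $q_i$ and $\chi_i$. Indeed, one may take $\iota v=v\ot v$ on highest vectors, and for $\lambda,\mu$ as in \eqref{eq:normal}
\[
\tau v=\frac{v\ot F_iv}{\chi_i(\mu)[\mu]}-q_i^{\lambda_i}\frac{F_iv\ot v}{[\lambda]},\qquad
\sigma(F_iv\ot v)=-v,\qquad\sigma(v\ot F_iv)=\chi_i(\mu)q_i^{-\mu_i}v.
\]
So everything above applies to $\D$ as well. Let $\Gamma:\C\to\D$ be a linear equivalence preserving labels. Let $\theta:\M(V)\to\M(\Gamma V)$ be the natural isomorphism of modules with $\theta v_\lambda=v_\lambda$.

Each word in the $F_i$ is, up to a scalar, a word in the operators $\Phi_\rho$ applied after a translation $T_\eta$. A step $\Phi_\rho$ lowers each component of $\nu$ by at most one. Therefore $S(\kappa,\lambda)_\beta\to\M(X_\lambda)_{\lambda-\beta}$ is surjective, and so bijective, for all $\lambda$ once $\kappa\ge(2\operatorname{ht}\beta+1)\rho$. Thus $\theta$ identifies the multiplicity spaces of $\C$ and $\D$ when the first weight is large relative to the level. It respects $\iota,p,\tau,\sigma$ and the operators $T_\eta,\Phi_\eta,\Psi_\eta$.

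\step5 \emph{The map $\theta$ intertwines all the operators $R(a,p)$ and $R(a,\sigma^i)$.}

Let $f\in H(\kappa,\nu;V)$. By \eqref{eq:comp}, a word $w$ in the $T_\eta$ and $\Phi_\eta$ satisfies $wf=R(w(\mathrm{id}_{X_\nu}),p)f$. The scalars in the definition of $F_i$ depend only on $\nu$. Hence, for a polynomial $u$ in the $F_i$,
\[
\cl a=uv_\nu\quad\Longrightarrow\quad\cl{R(a,p)f}=u\cl f.
\]
Denote this vector by $\cl a\cdot f$. Next let $a=T_{\eta'}a_0$, where $a_0$ has base $\eta$, and $\zeta=\eta'+\eta$. Expanding $\Psi_{\eta'}R_\eta(a_0,p)f$ by \eqref{eq:comp} as in Step 3 gives
\begin{equation}\label{eq:star}
[\kappa]\,\cl{R_\zeta(a,\sigma^i)f}=\frac{[\zeta+\kappa]}{[\zeta]}(E_i\cl a)\cdot f-\chi_i(\kappa)E_i(\cl a\cdot f).
\end{equation}
Both formulas are preserved by $\theta$, which proves the assertion.

We record a consequence. \emph{Let $a\in S(\zeta,\kappa+\lambda)_\beta$ with $\beta\ne0$ and $\zeta,\kappa,\lambda$ large. Then}
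\begin{equation}\label{eq:inj}
(\sigma^i\ot1)(1\ot\iota_{\kappa\lambda})a=0\ \text{ for all }i\quad\Longrightarrow\quad a=0.
\end{equation}
Write $\nu=\kappa+\lambda$ and $\cl a=uv_\nu$. By \eqref{eq:EF}, for every $\mu$ we have $E_iuv_\mu=\chi_i(\mu)u_i(\mu_i)v_\mu$, where $u_i(m)$ is a combination of $[m]_i$ and $[m+1]_i$ with polynomials in the $F$'s as coefficients. Any such function satisfies
\[
[\zeta+\kappa]\,u_i(\nu_i)-[\zeta]\,u_i(\lambda_i)=[\kappa]\,u_i(\nu_i+\zeta_i).
\]
So \eqref{eq:star} with $f=\iota_{\kappa\lambda}$ shows that $u_i(\nu_i+\zeta_i)v_\lambda=0$ for all $i$. By Proposition \ref{prop:model}, the vector $uv_{\nu+\zeta}$ is then killed by all $E_i$. It is therefore zero, and so is $uv_\nu$.

\step6 \emph{For each $\beta$, the map $\theta$ respects the associativity constraint of $S(\eta,\kappa,\lambda)_\beta$ for all $\lambda$ and all sufficiently large $\eta,\kappa$.}

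The two bracketings give two isomorphisms $\theta^L,\theta^R$ from this space to its counterpart in $\D$. Put $\Omega=(\theta^L)^{-1}\theta^R$ and $\Delta=\Omega-1$. Step 5 says that
\begin{equation}\label{eq:rows}
(p\ot1)\Delta=0,\qquad(\sigma^i\ot1)\Delta=0.
\end{equation}
We show $\Delta=0$ by induction on the height of $\beta$, and may assume $\beta\ne0$. For large $\eta,\eta',\kappa$, comparing the five bracketings of $S(\eta,\eta',\kappa,\lambda)_\beta$ gives
\[
\Omega_{123}\,\Omega_{1,23,4}\,\Omega_{234}=\Omega_{12,3,4}\,\Omega_{1,2,34}.
\]
By induction, each factor is the identity except on the summand where its triple has level $\beta$. For example, $\Omega_{1,23,4}=1+(1\ot\iota\ot1)\Delta(1\ot p\ot1)$, with $\Delta=\Delta(\eta,\eta'+\kappa,\lambda)$.

Compose on the left with $\sigma^i\ot1\ot1$. This morphism is unchanged by $\Omega_{123}$ and $\Omega_{1,2,34}$, by \eqref{eq:rows}. It is unchanged by $\Omega_{12,3,4}$, which acts only on the Cartan part of the first two factors. Hence every $y$ fixed by $\Omega_{234}$ satisfies
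\[
(\sigma^i\ot1\ot1)(1\ot\iota\ot1)\Delta(1\ot p\ot1)y=0\qquad\text{for all }i.
\]
In the left bracketing, $\Delta(1\ot p\ot1)y$ has no Cartan component, by \eqref{eq:rows}. Applying \eqref{eq:inj} to its other components gives $\Delta(1\ot p\ot1)y=0$.

First take $y=(1\ot y')a$ with $a$ of nonzero level. It is fixed by $\Omega_{234}$, and $(p\ot1)y'$ is arbitrary. So $\Delta$ kills all $(1\ot f)a$ with $a$ of nonzero level, provided its middle weight is a sum of two large weights. Enlarging $\kappa$ accordingly, take next $y=(1\ot y')\iota$ with $y'=(1\ot f)\tau^i$. This vector is now known to be fixed by $\Omega_{234}$. The vectors $(p\ot1)y'=\Phi_{\eta'}f$, for varying $i$ and $f$, span $S(\eta'+\kappa,\lambda)_\beta$, because $L(\lambda)$ is generated by $v_\lambda$. So $\Delta$ also kills all $(1\ot f)\iota$, and $\Delta=0$.

\step7 \emph{The functor $\Gamma$ is monoidal.}

Fix $V,V'$ and a weight. For large bases, the rule $\theta f*\theta g\mapsto\theta(f*g)$ defines an isomorphism
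\[
H(\kappa,\nu;\Gamma V\ot\Gamma V')\to H(\kappa,\nu;\Gamma(V\ot V')).
\]
By Step 6, $\theta$ intertwines all $R_\eta(a,b)$ of bounded level when $\eta$ and $\kappa$ are large. Only boundedly many levels contribute to \eqref{eq:prod}, so these isomorphisms commute with $T_\eta,\Phi_\eta,\Psi_\eta$ for large $\eta$. They therefore define a module isomorphism $\M(\Gamma V\ot\Gamma V')\to\M(\Gamma(V\ot V'))$. By Step 4 it comes from a unique isomorphism $J_{V,V'}:\Gamma V\ot\Gamma V'\to\Gamma(V\ot V')$, natural in $V$ and $V'$. The two ways of applying $J$ to a triple product both send $\theta f*\theta g*\theta h$ to $\theta(f*g*h)$. Hence they agree, and $(\Gamma,J)$ is a monoidal equivalence.
\end{proof}

\section{Crystal Algebras}

Suppose now that $\g$ is finite-dimensional and $P$ is its weight lattice. Duality alone then distinguishes the two cases of Theorem \ref{thm:main}.

\begin{cor}
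If some $X_\lambda$ with $\lambda\ne0$ has a left or right dual, then $\C$ is a twist of a quantum category.
\end{cor}

\begin{proof}
The dual must be $X_{\lambda^*}$, where $\lambda^*$ is the highest weight of the contragredient module. Let $b$ be the lowest element of $\B(\lambda^*)$. In $u_\lambda\ot b\ot u_\lambda$ the first two factors form the trivial component, but the last two do not, since $b$ is not maximal. So in $\Crys(\g)^\omega$ both composites of a coevaluation with an evaluation on $X_\lambda$ vanish.
\end{proof}

Finally let $\g$ be of type $\mathrm G_2$, $\mathrm F_4$ or $\mathrm E_8$, and let $\vartheta$ be its highest short root. Any category of type $\g$ contains a nonzero multiplication $\mathfrak m:X_\vartheta\ot X_\vartheta\to X_\vartheta$, unique up to a scalar. Classically it is the product on the traceless octonions, the product on the traceless part of the exceptional Jordan algebra, or the Lie bracket of $\mathrm E_8$. Its crystal version is the crystal algebra of \cite[\S5]{BFKL}.

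\begin{cor}
For these $\g$, exactly one of the following holds.
\begin{itemize}
\item[(1)] The space $\M(X_\vartheta)$ is a sum of lines indexed by $\B(\vartheta)$, and $\mathfrak m$ multiplies these lines as in the crystal algebra.
\item[(2)] The category $\C$ is monoidally equivalent to that of finite-dimensional type $1$ modules of $U_q(\g)$, where $q=1$ or $q$ is not a root of unity. The equivalence carries $(X_\vartheta,\mathfrak m)$ to the corresponding quantum algebra.
\end{itemize}
\end{cor}

\begin{proof}
In the frozen case, (1) follows from \eqref{eq:mono}. In the melted case $P=Q$, so no twist is needed. We may choose $q_i=q^{s_i}$, and then $\chi_i(\alpha_j)$ is an alternating bicharacter of $P$. Multiplying each $\iota_{\lambda\mu}$ by a bicharacter $\phi(\lambda,\mu)$ preserves Step 1 of Section \ref{sec:melt} and multiplies $\chi_i$ by $\phi(\alpha_i,\cdot)/\phi(\cdot,\alpha_i)$. A suitable $\phi$ makes all $\chi_i$ trivial, and (2) follows from Proposition \ref{prop:melt}.
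\end{proof}

Thus in any melting of these crystal algebras that keeps the tensor product rules and makes one $z_i$ nonzero, the multiplication satisfies all the identities of the quantum algebra.

\end{document}
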